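# The least volume of a body of constant width in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r_n$ be the least effective radius of a body of constant width 2 in $\mathbb R^n$. We prove that $\lim r_n$ exists and exceeds $0.87$. The previous asymptotic lower bound was Schramm's $\sqrt3-1=0.732\ldots$ from 1988. The upper bound, due to Arman, Bondarenko, Nazarov, Prymak and Radchenko, is $0.8907\ldots$, and we show that it is exact for bodies invariant under coordinate permutations. The same method bounds the Borsuk number by $1.179^n$ for large $n$.

## 1. Introduction

Let $\Omega_n$ be the volume of the unit ball, and let $r_n$ be the minimum of $(\operatorname{Vol}K/\Omega_n)^{1/n}$ over bodies $K\subset\mathbb R^n$ of constant width 2. Finding $r_n$ is the Blaschke–Lebesgue problem.

Schramm [S1] proved that $r_n\ge\sqrt{3+2/(n+1)}-1$. He asked whether $r_n$ stays away from 1, and whether it converges. Arman, Bondarenko, Nazarov, Prymak and Radchenko [ABNPR] answered the first question. Their bodies, which are invariant under coordinate permutations, give
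$$\limsup r_n\le r_*=0.89071\ldots,$$
where $r_*$ is the only root of $8r^6-76r^4+54r^2+1$ in $(0,1]$. The 2026 paper [HPS] records these two bounds and lists convergence as open.

**Theorem 1.** The limit $r_\infty=\lim r_n$ exists, and $0.87<r_\infty\le r_*$. In every dimension, every body $K$ of constant width 2 satisfies
$$\operatorname{Vol}K\ \ge\ \tfrac14\,r_\infty^n\,\Omega_n\ >\ \tfrac14\,(0.87)^n\,\Omega_n .$$

The gap between the bounds thus shrinks from $0.159$ to $0.021$. I do not determine $r_\infty$. I conjecture that it equals $r_*$, and prove this under symmetry.

**Theorem 2.** Among bodies of constant width 2 in $\mathbb R^n$ invariant under coordinate permutations, the least effective radius tends to $r_*$.

**Theorem 3.** For large $n$, every body of constant width in $\mathbb R^n$ is illuminated by at most $1.179^n$ directions. Hence every bounded set of positive diameter in $\mathbb R^n$ splits into at most $1.179^n$ parts of smaller diameter.

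The classical base in Theorem 3 is $\sqrt{3/2}=1.2247\ldots$, due to Schramm [S2] and, for partitions, also to Bourgain and Lindenstrauss [BL]. Two AI-originated notes cited in [ABPR] announce improvements for Borsuk's problem. I have not seen them, so I claim no priority for Theorem 3.

**Method.** We reduce volume to a partition function depending on a parameter $\theta$. A Gaussian change of variables bounds it at $\theta=1/2$. To increase $\theta$, we run the Hamiltonian flow that preserves the associated Gibbs measure. The diameter condition restricts the spectrum of this flow, and this gives a differential inequality in $\theta$.

Gaussian correlations were used for the spherical problem in [HPS]. As I recall, Jacobians of projections of Gaussian vectors also appear in the proof of Mahler's conjecture [O]. Our spectral certificates follow the idea of Delsarte's linear programming bound.

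**Standard facts.** For a compact set $L$, put $d_L(x)=\max_{y\in L}|x-y|$. We use the following facts (see [MMO]).

- Every set of diameter 2 lies in a body of constant width 2.
- Such a body satisfies $K=\{d_K\le2\}$, and $\min d_K\le\sqrt2$ by Jung's theorem.
- If $u$ is an outer unit normal at $x\in\partial K$, then $x-2u\in K$.

Throughout, $G$ denotes a standard Gaussian vector.

## 2. Existence of the limit

**Lemma 4.** For every $K\subset\mathbb R^n$ of constant width 2 there is $b>0$ such that
$$\int_{\mathbb R^n}e^{-b(d_K^2-4)}\,dx\le 4\Big(\frac{2\pi e}{n}\Big)^{n/2}\frac{\operatorname{Vol}K}{\Omega_n}.$$

*Proof.* Let $v(t)=\operatorname{Vol}\{d_K\le t\}$. By Brunn–Minkowski, $v^{1/n}$ is concave on $[\min d_K,\infty)$. So on this interval
$$v(t)^{1/n}\le v(2)^{1/n}\big(1+\kappa(t-2)\big)$$
for some $\kappa>0$. Taking $t=\sqrt2$ shows that $\kappa<2$.

Put $b=n\kappa/4<n/2$. Then $v(t)\le v(2)e^{4b(t-2)}$ for all $t\ge0$. The integral in the lemma equals
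$$\int_0^\infty 2bt\,e^{-b(t^2-4)}v(t)\,dt\le v(2)\int_0^\infty2bt\,e^{-b(t-2)^2}dt\le(1+4\sqrt{\pi b})\,v(2)\le4\sqrt{\pi n}\,v(2).$$
Stirling's formula gives $\sqrt{\pi n}\,\Omega_n\le(2\pi e/n)^{n/2}$, which finishes the proof. ∎

Let $K\subset\mathbb R^m$ attain $r_m$, and write $n=Nm+j$ with $0\le j<m$. The set $(N^{-1/2}K)^N\times\{0\}\subset\mathbb R^n$ has diameter 2, so it lies in a body $K'$ of constant width 2.

Every point $(N^{-1/2}x_1,\dots,N^{-1/2}x_N,w)$ of $K'$ satisfies $\sum_i d_K(x_i)^2\le4N$ and $|w|\le2$. With $b$ from Lemma 4, this gives
$$\operatorname{Vol}K'\le4^jN^{-mN/2}\Big(\int_{\mathbb R^m} e^{-b(d_K^2-4)}\Big)^N .$$
Since $\Omega_n^{1/n}\sim\sqrt{2\pi e/n}$, Lemma 4 yields
$$\limsup_{n\to\infty} r_n\le4^{1/m}r_m\qquad\text{for every }m .$$
So $r_\infty$ exists, and $r_m^m\ge r_\infty^m/4$. For Theorem 1 it remains to prove that $r_\infty>0.87$.

## 3. A functional problem

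Let $C\subset\mathbb R^n$ be nonempty, compact and convex. Call a bounded lower semicontinuous function $\psi:C\to\mathbb R$ *admissible* if $\psi(y)-|y|^2$ is convex and
$$\psi(y)+\psi(y')\ge|y-y'|^2\qquad(y,y'\in C).\tag{1}$$
For $\lambda>0$, the dilate $\psi_\lambda(y)=\lambda^2\psi(y/\lambda)$ is admissible on $\lambda C$.

**Lemma 5.** Let $L$ be compact, and let $a:L\to\mathbb R$ be continuous and satisfy (1). Then there is an admissible $\psi$ on $\operatorname{conv}L$ with $\psi\le a$ on $L$. It is invariant under every isometry preserving $L$ and $a$.

*Proof.* Let $\psi(y)$ be the minimum of $\mathbb E[a(Y)-|Y-y|^2]$ over random points $Y\in L$ with mean $y$. Then $\psi-|y|^2$ is the closed convex envelope of $a-|y|^2$. For independent $Y,Y'$ with means $y,y'$,
$$|y-y'|^2=\mathbb E|Y-Y'|^2-\mathbb E|Y-y|^2-\mathbb E|Y'-y'|^2 .$$
This gives (1). ∎

For $0<\theta<1$ define
$$V(x)=\tfrac12\max_{y\in C}\big(|x+\theta y|^2-\theta\psi(y)\big),\qquad Z_\theta(\psi)=(2\pi)^{-n/2}\int_{\mathbb R^n}e^{-V}.$$
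Let $c(\theta)$ be the infimum of $Z_\theta(\psi)^{1/n}$ over all $n$ and all admissible $\psi$.

We have $V=\frac12|x|^2+\theta\Phi^*$, where $*$ is the Legendre transform and $\Phi=\frac12(\psi-\theta|y|^2)$ is $(1-\theta)$-strongly convex. Hence the maximizer $y(x)=\nabla\Phi^*(x)$ is unique, and
$$\langle x-x',\,y(x)-y(x')\rangle\ge(1-\theta)\,|y(x)-y(x')|^2 .\tag{2}$$
The gradient
$$z(x):=\nabla V(x)=x+\theta y(x)$$
is therefore $(1-\theta)^{-1}$-Lipschitz.

Now let $\operatorname{diam}L\le\delta$, and apply Lemma 5 with $a=\delta^2/2$. Put $b=\theta^2\lambda^2/2$. The potential of $\psi_\lambda$ satisfies $V(-\theta\lambda x)\ge b\,(d_L(x)^2-\delta^2/(2\theta))$. So for every $b>0$,
$$\int e^{-b(d_L^2-\delta^2/(2\theta))}\,dx\ \ge\ (\pi/b)^{n/2}Z_\theta(\psi_\lambda)\ \ge\ (\pi/b)^{n/2}c(\theta)^n.\tag{3}$$

Take $L=K$ of constant width 2 and $\theta>1/2$, and put $\Delta=4-2/\theta$. For all $b>0$ we have $(\pi/b)^{n/2}e^{b\Delta}\ge(2\pi e\Delta/n)^{n/2}$. Lemma 4 and (3) therefore give
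$$\frac{\operatorname{Vol}K}{\Omega_n}\ge\frac14\,\Delta^{n/2}\inf_{\lambda>0}Z_\theta(\psi_\lambda),\qquad\text{and hence}\qquad r_\infty\ge c(\theta)\sqrt{4-2/\theta}.\tag{4}$$

## 4. A Gaussian estimate

**Proposition 6.** Let $0\le\tau<\theta<1$, and put
$$\mu=\theta-\tau,\qquad t=\sqrt{1-\mu^2/\theta},\qquad \kappa=(1-\mu)\log\frac{1-\mu}{1-\theta},\qquad\Gamma=\theta t(1+t).$$
Then
$$2\log c(\theta)\ge\log t-\frac{2\mu\kappa+\kappa^2/t}{\Gamma}.$$

*Proof.* Let $\tilde y=\nabla(\Phi+\frac\tau2|y|^2)^*$ and $T(g)=g-\tau\tilde y(g)$. Then $y(T(g))=\tilde y(g)$. The map $\tilde y$ is Lipschitz, and almost everywhere its derivative is symmetric with eigenvalues in $[0,1/(1-\mu)]$. So $T$ is a bi-Lipschitz bijection, and concavity of the logarithm gives
$$\log\det DT\ge-\kappa\operatorname{div}\tilde y .$$

Take $g=g_0+\sqrt t\,G$ and $Y=\tilde y(g)$. Choose $g_0$ so that $\mathbb E[g+\mu Y]=0$. This is possible because that expectation is the gradient of a strongly convex function of $g_0$. Changing variables by $T$ and applying Jensen's inequality,
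$$2\log Z_\theta(\psi)\ge n\log t+n-\mathbb E|g+\mu Y|^2+\theta\,\mathbb E\psi(Y)-2\kappa\,\mathbb E\operatorname{div}\tilde y(g).\tag{5}$$

Write $Y=\mathbb EY+Y_1+Y_2$, where $Y_1$ is the Hermite component of degree 1 in $G$ and $Y_2$ collects the degrees at least 2. Use $L^2$ norms and inner products. Orthogonality and Gaussian integration by parts give
$$\mathbb E|g+\mu Y|^2=\|\sqrt t\,G+\mu Y_1\|^2+\mu^2\|Y_2\|^2,\qquad\mathbb E\operatorname{div}\tilde y(g)=\langle G,Y_1\rangle/\sqrt t .$$

Let $G'$ be a standard Gaussian vector with correlation $-t$ with $G$, and let $Y'$ be the corresponding copy of $Y$. Hermite components of degree $j$ have correlation $(-t)^j$. So (1) gives
$$\mathbb E\psi(Y)\ge\tfrac12\mathbb E|Y-Y'|^2\ge(1+t)\|Y_1\|^2+(1-t^2)\|Y_2\|^2 .$$

Substitute these into (5). Since $\theta(1-t^2)=\mu^2$, the terms in $Y_2$ cancel, leaving
$$2\log Z_\theta(\psi)\ge n(\log t+1-t)-\frac{2(\mu t+\kappa)}{\sqrt t}\langle G,Y_1\rangle+\Gamma\|Y_1\|^2 .$$
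Completing the square, the right side is at least
$$n\Big(\log t+1-t-\frac{(\mu t+\kappa)^2}{t\,\Gamma}\Big).$$
This is the claimed bound, because $\mu^2t/\Gamma=1-t$. ∎

With $\theta=0.81$ and $\tau=0.14$, Proposition 6 and (4) already give $r_\infty>0.858$.

To go further, we use the proposition only at $\theta=1/2$, with $\tau=1/8$. Then $\mu=3/8$, $t^2=23/32$ and $\kappa=\frac58\log\frac54$, so
$$2\log c(1/2)\ge-0.16513-0.16284>-0.328.\tag{6}$$

## 5. A Hamiltonian estimate

Fix $A>0$, $\eta\ge0$ and $k>1$. Also fix finitely many times $t_j$ and weights $w_j\ge0$ with sum 1. Put
$$W(v)=1-\sum_jw_j\cos(t_jv)+\eta v^2,\qquad\varrho(v)=\frac{v^2-1}{kv^2-1},\qquad H=W-A(1-\varrho^2).$$
Call these data a *certificate* if $H(v)\ge0$ for all $v\ge0$ with $kv^2\ne1$. With $q=k/(k-1)$, define
$$P(\theta)=(2q-1)\theta-\frac{q^2\theta^2}{A}\Big(1+\frac{\eta}{k(1-\theta)}\Big).$$

**Proposition 7.** If a certificate has $P>0$ on $[\theta_0,\theta_1]\subset(0,1)$, then
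$$2\log c(\theta_1)\ge2\log c(\theta_0)-\int_{\theta_0}^{\theta_1}\frac{d\theta}{P(\theta)} .$$

*Proof.* **Step 1: the flow.** Fix $\theta$ and $\psi$. Let $(x,p)\in\mathbb R^{2n}$ have density proportional to $e^{-V(x)-|p|^2/2}$. Write $y=y(x)$ and $z=z(x)$, and put
$$J=\mathbb E\langle z,y\rangle,\qquad\Psi=\mathbb E\psi(y).$$
The system $\dot x=p$, $\dot p=-z(x)$ is globally Lipschitz. Its flow preserves energy and Lebesgue measure, and so it preserves this probability measure.

Composition with the flow is thus a strongly continuous unitary group on vector-valued $L^2$. Its generator $\mathcal A$ satisfies
$$\mathcal Ax=p,\qquad\mathcal A^2x=-z,\qquad\theta y=-(\mathcal A^2+1)x.$$
Let $\sigma$ be the spectral measure of $x$, with $\mathcal A$ acting as $i\omega$. Then
$$\int\omega^2d\sigma=\mathbb E|p|^2=n,\qquad\int\omega^2(\omega^2-1)\,d\sigma=\theta J.\tag{7}$$

**Step 2: two restrictions on the spectrum.** Let $y_t$ be the value of $y$ at time $t$. By (1) and stationarity,
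$$\int(1-\cos t\omega)(\omega^2-1)^2d\sigma=\tfrac12\theta^2\,\mathbb E|y_t-y|^2\le\theta^2\Psi.\tag{8}$$
Applying (2) at times $0$ and $t$ and averaging gives
$$(1-\theta)\int(1-\cos t\omega)(\omega^2-1)^2d\sigma\le\theta\int(1-\cos t\omega)(\omega^2-1)\,d\sigma .$$
Divide by $t^2/2$ and let $t\to0$. Use Fatou's lemma on the left. On the right use dominated convergence, which applies since $\int\omega^4d\sigma=\mathbb E|z|^2<\infty$. We obtain
$$\int\omega^2(\omega^2-1)^2d\sigma\le\frac{\theta^2J}{1-\theta}.\tag{9}$$

**Step 3: the certificate.** Put $v=\omega/\sqrt k$. Then $1-\varrho(v)=\omega^2/(q(\omega^2-1))$, and $H\ge0$ becomes
$$W(\omega/\sqrt k)\,(\omega^2-1)^2\ge\frac A{q^2}\Big((2q-1)\,\omega^2(\omega^2-1)-\omega^2\Big).$$
This holds for all real $\omega$, by evenness and continuity. Integrate against $\sigma$ and use (7)–(9). With $h=q^2\theta^2/A$, the result is
$$(P+h)J-h\Psi\le n.\tag{10}$$

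**Step 4: integration in $\theta$.** Let $\lambda(\theta)>0$ solve
$$\frac{\theta\lambda'}{\lambda}=\chi:=\frac h{2P}-\frac12,\qquad\lambda(\theta_1)=1 .$$
The potential of $\psi_{\lambda}$ is $\frac12\max_{u\in C}(|x+\theta\lambda u|^2-\theta\lambda^2\psi(u))$. The maximizer is unique, so the envelope theorem gives
$$\frac{dV}{d\theta}=(1+\chi)\langle z,y\rangle-(\tfrac12+\chi)\,\psi_\lambda(y).$$
This derivative is $O(1+|x|)$, and $V=\frac12|x|^2+O(1+|x|)$, so we may differentiate under the integral. Applying (10) to $\psi_\lambda$,
$$-\frac d{d\theta}\log Z_\theta(\psi_{\lambda(\theta)})=\frac{(P+h)J-h\Psi}{2P}\le\frac n{2P}.$$
Integrate over $[\theta_0,\theta_1]$ and take the infimum over $n$ and $\psi$. ∎

## 6. Proof of Theorem 1

**Lemma 8.** The following are certificates, where $1^\circ=\pi/180$.

| | $t_j$ | $w_j$ | $\eta$ | $k$ | $A$ |
|---|---|---|---|---|---|
| I | $120^\circ,180^\circ,240^\circ$ | $0.48,\ 0.345,\ 0.175$ | $0.047$ | $14/9$ | $1.715$ |
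| II | $115^\circ,190^\circ,265^\circ$ | $0.51,\ 0.35,\ 0.14$ | $0.062$ | $2$ | $1.625$ |

*Proof.* In both cases $W\ge0$ and $|W''|\le\sum w_jt_j^2+2\eta<9.1$. On $(k^{-1/2},\infty)$ the function $\varrho$ is increasing and concave, with $\varrho(1)=0$ and $\varrho'(1)=2/(k-1)$.

*The range $v<k^{-1/2}$.* Here $\varrho\ge1$, so $H\ge0$.

*The range $k^{-1/2}<v\le1.1$.* Write $v=1+u$. In case I, $H(1)=0.0045$ and $0.32<W'(1)<0.34$. In case II, $H(1)>0.009$ and $0.20<W'(1)<0.21$.

For $u\le0$, concavity gives $\varrho^2\ge4u^2/(k-1)^2$. Taylor's formula for $W$ then gives
$$H\ge0.0045-0.34|u|+17u^2\quad\text{(I)},\qquad H\ge0.009-0.21|u|+1.95u^2\quad\text{(II)}.$$
Both quadratics have negative discriminant.

For $0\le u\le0.1$, concavity gives $\varrho\ge10\varrho(1.1)u$, so $A\varrho^2\ge3.5u^2$. Hence $H\ge0.2u-1.05u^2\ge0$ in both cases.

*The ranges $[1.1,3]$ in case I and $[1.1,4]$ in case II.* The table lists $1000\,H(m+j/10)$, with error less than 1.

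| | $j=1$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|---|
| I, $m=1$ | 107 | 182 | 196 | 170 | 124 | 78 | 41 | 20 | 14 | 21 |
| I, $m=2$ | 35 | 48 | 56 | 56 | 48 | 35 | 23 | 17 | 24 | 47 |
| II, $m=1$ | 44 | 62 | 58 | 41 | 26 | 18 | 21 | 32 | 47 | 58 |
| II, $m=2$ | 63 | 59 | 48 | 33 | 20 | 14 | 17 | 29 | 47 | 67 |
| II, $m=3$ | 82 | 88 | 82 | 68 | 54 | 52 | 77 | 142 | 261 | 436 |

On a grid interval $[a,a+0.1]$, the function $\varrho$ lies above its linear interpolant, which is nonnegative. So $H$ falls below its own linear interpolant by at most
$$\frac{9.1\,(0.1)^2}{8}+\frac A4\big(\varrho(a+0.1)-\varrho(a)\big)^2 .$$
The increment of $\varrho$ is below $0.117$ for $a\ge1.1$, and below $0.032$ for $a\ge1.4$. The error is therefore below $0.018$ on $[1.1,1.4]$ and below $0.012$ afterwards. The tabulated values exceed these errors.

*The tail in case I.* The cosine sum is unchanged by $v\mapsto6-v$, while $\eta v^2+A\varrho^2$ increases for $v\ge1$. So $H(v)\ge H(6-v)\ge0$ on $[3,5]$. For $v\ge5$ we have $W\ge1.175$ and $A(1-\varrho^2)<1.07$.

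*The tail in case II.* For $v\ge4$ we have $A(1-\varrho^2)<1.25$. On $[4,5]$ we have $\cos(t_1v)\le0$, so $W\ge0.51+16\eta>1.5$. For $v\ge5$ we have $W\ge25\eta>1.5$. ∎

The corresponding functions $P$ satisfy the following lower bounds.

| $\theta$ | 0.50 | 0.55 | 0.60 | 0.65 | 0.70 | 0.75 | 0.80 | 0.81 |
|---|---|---|---|---|---|---|---|---|
| $P_{\rm I}\ge$ | 1.088 | 1.054 | 0.989 | 0.891 | 0.754 | | | |
| $P_{\rm II}\ge$ | | | | | 0.769 | 0.693 | 0.580 | 0.551 |

Each $P$ is concave. So it is positive between these nodes, $1/P$ is convex there, and the trapezoid rule gives an upper bound:
$$\int_{0.5}^{0.7}\frac{d\theta}{P_{\rm I}}+\int_{0.7}^{0.81}\frac{d\theta}{P_{\rm II}}<0.2103+0.1655<0.376 .$$
By (6) and Proposition 7, $2\log c(0.81)>-0.704$. Now (4) gives
$$2\log r_\infty>\log\tfrac{124}{81}-0.704>-0.2782>2\log0.87=-0.27852\ldots$$
This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

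Write $s=\sqrt{1-\theta}$.

**Lemma 9.** In dimension one, $Z_\theta(\psi)\ge(1+s)/2$ for every admissible $\psi$.

*Proof.* Let $Q=(\psi/2)^*$. Then $0\le Q''\le1$ almost everywhere, and $V=(z^2/2-\theta Q)^*$. By (1), $Q(z)+Q(-z)\le z^2/2$. Hence
$$\tilde Q(z):=\tfrac14z^2+\tfrac12\big(Q(z)-Q(-z)\big)\ge Q(z).$$
Put $f=z^2/2-\theta\tilde Q$. Then $f^*\ge V$ and $f(0)=0$. Moreover $s^2\le f''\le1$ and $f''(z)+f''(-z)=1+s^2$.

Let $E(z)=f^*(f'(z))=\int_0^zuf''(u)\,du$. Substituting $x=f'(z)$ and integrating by parts,
$$\int_{\mathbb R}e^{-V}\ge\int_{\mathbb R}e^{-E(z)}\frac{E'(z)}z\,dz=\int_0^\infty\frac{2-e^{-E(z)}-e^{-E(-z)}}{z^2}\,dz .$$
The numbers $E(\pm z)$ lie in $[s^2z^2/2,\,z^2/2]$ and have the same sum as the endpoints. By convexity of the exponential, the integrand is smallest when they equal the endpoints. In that case the integral is $(1+s)\sqrt{\pi/2}$. ∎

**Lemma 10.** For fixed $\theta$, uniformly over permutation-invariant admissible $\psi$ in dimension $n$,
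$$\log Z_\theta(\psi)\ge n\log\frac{1+s}2-o(n).$$

*Proof.* Let $\mathcal T$ be the convex set of $C^1$ maps $T:\mathbb R\to\mathbb R$ with $0<T'\le1$ and $\mathbb E\log T'(G_1)>-\infty$. These maps act on vectors coordinatewise.

Let $\xi$ be the increasing rearrangement of $G$, and let $C^\uparrow$ be the set of points of $C$ with nondecreasing coordinates. For $T\in\mathcal T$ and $y\in C^\uparrow$, put
$$F(T,y)=n\,\mathbb E\log T'(G_1)+\tfrac n2-\tfrac12\mathbb E|T(\xi)+\theta y|^2+\tfrac\theta2\psi(y).$$

Fix $y$. Duality for the assignment problem gives numbers $a_i$ with $a_i+a_j\ge(y_i-y_j)^2$ and
$$\sum_i a_i=\tfrac12\max_{\pi\in S_n}|y-\pi y|^2\le\psi(y).$$
The last inequality uses (1) and invariance. By Lemma 5, there is a one-dimensional admissible $\varphi$ with $\sum_i\varphi(y_i)\le\psi(y)$.

Let $V_1$ be the potential of $\varphi$. Let $T$ be the increasing map taking the standard Gaussian measure to the density proportional to $e^{-V_1}$. Since $V_1-x^2/2$ is convex, Caffarelli's contraction theorem [C] gives $T'\le1$. Also $e^{-V_1(T(g))}T'(g)=Z_\theta(\varphi)e^{-g^2/2}$. Hence $T\in\mathcal T$, and by Lemma 9,
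$$F(T,y)\ge n\,\mathbb E\big[\log T'(G_1)+\tfrac12-V_1(T(G_1))\big]=n\log Z_\theta(\varphi)\ge n\log\tfrac{1+s}2 .$$

The function $F$ is concave in $T$. It is convex and lower semicontinuous in $y$ on the compact convex set $C^\uparrow$. The minimax theorem [F] therefore gives a single $T$ with
$$F(T,y)\ge n\log\tfrac{1+s}2-1\qquad\text{for all }y\in C^\uparrow.$$

Put $\bar x=\mathbb ET(\xi)$. Its coordinates are nondecreasing, so by the rearrangement inequality the maximum defining $V(\bar x)$ is attained in $C^\uparrow$. Thus
$$n\,\mathbb E\log T'(G_1)+\tfrac n2-V(\bar x)\ge n\log\tfrac{1+s}2-1 .$$

Now $V$ is permutation-invariant, $\nabla V$ is $s^{-2}$-Lipschitz, and $T$ is 1-Lipschitz. Therefore
$$\mathbb EV(T(G))=\mathbb EV(T(\xi))\le V(\bar x)+\frac1{2s^2}\sum_i\operatorname{Var}\xi_i .$$
The last sum is $o(n)$. Indeed, it is $n/2$ times the expected squared Wasserstein distance $W_2^2$ between two independent Gaussian empirical measures, and this expectation tends to zero.

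Finally, a change of variables and Jensen's inequality give
$$\log Z_\theta(\psi)\ge n\,\mathbb E\log T'(G_1)+\tfrac n2-\mathbb EV(T(G)).$$
Combining the last three displays proves the lemma. ∎

By Lemma 10 and the first inequality in (4), a permutation-invariant body of constant width 2 has effective radius at least $\sqrt R-o(1)$, where
$$R=\max_{0<s<1/\sqrt2}\frac{(1+s)(1-2s^2)}{2(1-s)} .$$
The maximum is attained in the interior, so the cubic $2s^3+2s^2-(1+2R)s+2R-1$ has a double root. Its discriminant is $8(8R^3-76R^2+54R+1)$, which must vanish. The isodiametric inequality gives $0<R\le1$, so $\sqrt R=r_*$. The bodies of [ABNPR] give the matching upper bound. ∎

## 8. Proof of Theorem 3

We have $e^{0.164}<1.179$, and the bound of Proposition 6 is continuous in $\theta$. By the computation (6), we can fix $\delta\in(1,1.1)$ such that $c:=c(\delta^2/2)>1/1.179$.

Let $N$ be a nonempty compact set of unit vectors with diameter at most $\delta$, and put $w(x)=\min_{u\in N}\langle x,u\rangle$. We claim that, for an absolute constant $C_0$ and large $n$,
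$$\mathbb P\{w(G)>0\}\ge c^n/(C_0n^2).\tag{11}$$

Since $d_N(x)^2=|x|^2+1-2w(x)$, inequality (3) with $\theta=\delta^2/2$ gives $\mathbb Ee^{tw(G)}\ge c^n$ for all $t>0$.

The function $w$ is concave, so $S(a)=\mathbb P\{w(G)>a\}$ is log-concave. As $0<S(0)\le1/2$ and $S(-\infty)=1$, there is $t>0$ with $S(a)\le S(0)e^{-ta}$ for all $a$.

To bound $t$, fix $u_0\in N$. All inner products in $N$ exceed $1/3$, so $w(au_0+x)\ge a/3-|x|$ for $a\ge0$. Hence $S(1)\ge e^{-O(n)}$, and so $t=O(n)$.

Now split the integral
$$\mathbb Ee^{tw(G)}=\int_{\mathbb R} te^{ta}S(a)\,da$$
at $-n/t$ and $4t+2\sqrt n$. The left part is at most $e^{-n}$. So is the right part, because $S(a)\le e^{-a^2/2}$ for $a\ge0$. The middle part is $O(n^2)S(0)$. Since $c>1/e$, this proves (11).

We finish with Schramm's argument [S2]. Let $K$ have constant width 2, and cover $\partial K$ by $e^{O(n)}$ compact pieces of diameter at most $2(\delta-1)$.

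Let $u,u'$ be outer unit normals at points $x,x'$ of one piece. Then $x-2u$ and $x'-2u'$ lie in $K$, so $|u-u'|\le\delta$. Thus (11) applies to the set $N$ of all normals of the piece. When $w(G)>0$, the direction $-G$ illuminates the whole piece.

By a union bound, $O(n^3c^{-n})$ independent directions illuminate all pieces with positive probability. This number is below $1.179^n$ for large $n$.

A convex body illuminated by $M$ directions is covered by $M$ smaller homothetic copies [MMO]. Every set of diameter 2 lies in a body of constant width 2, so the partition statement follows. ∎

**Remark.** If Lemma 9 held in all dimensions, in the form $c(\theta)\ge(1+\sqrt{1-\theta})/2$, then (4) would give $r_\infty=r_*$. I have not proved this inequality.
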